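\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{rmk}[thrm]{Remark}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bB}{\mathbf{B}}

\begin{document}

\title{Harder--Narasimhan Reduction Maps for Nef Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a nef divisor on a complex projective variety. We show that the nef reduction map is the first step of a canonical tower of fibrations, indexed by rational slopes between $0$ and $1$. Each base carries an induced nef divisor, and the numerical dimension is additive along the tower. For $A$ ample, the slopes are the exact growth exponents of the successive minima of $A+tL$. We also compute the leading term of the Seshadri constant of $A+tL$ at a very general point.
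\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a nef divisor on a complex projective variety $X$ of dimension $n$. The nef reduction map of \cite{tsuji} and \cite{bce} collapses the subvarieties through a very general point on which $L$ is numerically trivial. Eckl \cite{eckl} and Lehmann \cite{lehmann} extended it to pseudo-effective divisors. The dimension $n(L)$ of its image satisfies
\[
\kappa(L)\le \nu(L)\le n(L).
\]
For an abundant divisor the three numbers agree, so the reduction map accounts for the numerical dimension $\nu(L)$. Without abundance it may carry no information: it is the identity on Mumford's ruled surface, where $\nu(L)=1$.

One would like a geometric structure that accounts for $\nu(L)$ in every case. Eckl sought it in foliations. We construct one from algebraic fibrations, by allowing each direction in a fiber to contribute a fraction of a unit to $\nu(L)$.

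\subsection{The $\mu$-reduction maps}

\begin{defn}
Let $x\in X$ be very general. The \emph{polygon} of $L$ is the largest convex function $P$ on $[0,n]$ such that $P(\dim V)\le\nu(L|_V)$ for every subvariety $V$ containing $x$. The \emph{slopes} of $L$ are the numbers $\mu_i=P(i)-P(i-1)$, for $1\le i\le n$.
\end{defn}

The slopes are rational and non-decreasing, and their sum is $\nu(L)$. We will see that they lie in $[0,1]$. The slopes of a restriction $L|_V$ are always computed at a very general point of $V$.

\begin{thrm}\label{main}
Let $X$ be a projective variety, $L$ a nef Cartier divisor, and $\mu\ge0$ a real number. There is a dominant rational map $\pi_\mu:X\dashrightarrow Z$ whose fiber $F$ through a very general point $x$ is irreducible and has the following properties.
\begin{enumerate}
\item $F$ minimizes $\nu(L|_V)-\mu\dim V$ among all subvarieties $V\ni x$, and it contains every other minimizer.
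\item The slopes of $L|_F$ are the slopes of $L$ that are at most $\mu$. If $V\ni x$ and all slopes of $L|_V$ are at most $\mu$, then $V\subset F$.
\item Suppose $\mu<1$. After birational modifications of $X$ and $Z$, the map $\pi_\mu$ is a morphism and there is a nef $\mathbb{Q}$-divisor $L_Z$ on $Z$ such that $L-\pi_\mu^*L_Z$ is pseudo-effective and
\[
\nu(L|_{\pi_\mu^{-1}(W)})=\nu(L|_F)+\nu(L_Z|_W)
\]
for every subvariety $W$ through a very general point of $Z$. The slopes of $L_Z$ are the slopes of $L$ that exceed $\mu$.
\item $\pi_0$ is the nef reduction map. If $\mu<1$ is close to $1$, then $L_Z$ is big, and every rational map dominated by $L$ factors through $\pi_\mu$.
\end{enumerate}
Up to birational equivalence, $\pi_\mu$ is determined by $\mu$ and the numerical class of $L$. We call it the \emph{$\mu$-reduction map}.
\end{thrm}

Here $L$ \emph{dominates} $g:X\dashrightarrow\mathbb{P}^N$ if, on a resolution of $g$, the class $L-\epsilon g^*\mathcal{O}(1)$ is pseudo-effective for some $\epsilon>0$. The Iitaka fibration is an example.

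As $\mu$ increases the fibers grow, so the maps $\pi_\mu$ form a finite tower. It runs from the nef reduction map to a numerical form of the Iitaka fibration, and then to a point. An abundant divisor has only the slopes $0$ and $1$. In general every convex polygon with integral vertices and slopes in $[0,1]$ occurs (Example \ref{allpolygons}).

The case $\mu=0$ of the next statement is the connectedness principle behind the classical reduction maps.

\begin{cor}\label{chains}
Suppose that $X$ carries dominant families of subvarieties such that all slopes of $L$ on their very general members are at most $\mu$. If no non-constant rational function is constant along the very general members of all these families, then $\nu(L)\le\mu n$.
\end{cor}

For instance, if $X$ is connected in this sense by surfaces on which $L$ is strictly nef of square zero, then $\nu(L)\le n/2$.

\subsection{Multiplicities and Seshadri constants}

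Ambro and Ito \cite{ai} attach to a big divisor $D$ its successive minima $\lambda_1(D)\le\dots\le\lambda_n(D)$ at a very general point (Definition \ref{minimadefn}). For ample $D$, the first is the Seshadri constant $\varepsilon(D)$ at that point. The last is the supremum of the multiplicities at that point of effective $\mathbb{Q}$-divisors $\mathbb{Q}$-linearly equivalent to $D$.

\begin{thrm}\label{growth}
Let $L$ be a nef Cartier divisor and $A$ a nef and big Cartier divisor. There is a constant $C$ such that, for all $i$ and all rational $t\ge1$,
\[
C^{-1}t^{\mu_i}\le\lambda_i(A+tL)\le Ct^{\mu_i}.
\]
\end{thrm}

\begin{cor}\label{width}
Put $\nu=\nu(L)$. Either $L$ dominates a non-constant rational map, or $\lambda_n(A+tL)=O(t^{\nu/(\nu+1)})$.
\end{cor}

For the Seshadri constant we also obtain the coefficient. It is given by intersection numbers alone, with no multiplicities.

\begin{thrm}\label{seshadri}
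Let $A$ be an ample Cartier divisor. Let $L$ be a nef Cartier divisor that is not big and satisfies $n(L)=n$; equivalently, $0<\mu_1<1$. Then
\[
\lim_{t\to\infty}\frac{\varepsilon(A+tL)}{t^{\mu_1}}
=\min_V\left(\binom{d}{e}L^e\cdot A^{d-e}\cdot V\right)^{1/d},
\]
where $V$ runs over the subvarieties through a very general point with $d=\dim V>0$ and $e=\nu(L|_V)=\mu_1d$.
\end{thrm}

In particular, if $X$ is the only such subvariety, the Seshadri constant is asymptotically as large as possible: $\varepsilon(A+tL)\sim\vol(A+tL)^{1/n}$.

\subsection{Pseudo-effective divisors}

Theorem \ref{growth} uses both the nefness and the integrality of $L$. For a pseudo-effective $\mathbb{R}$-divisor even $\vol(A+tL)$ can grow with a non-integral exponent \cite{lesieutre}, and we prove nothing about exponents in that setting. For pseudo-effective $\mathbb{Q}$-divisors a canonical tower still exists, and one of its steps lies between the two maps of \cite{lehmann}; see Theorem \ref{psef}.

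\begin{rmk}
Section \ref{minimasection} concerns a single big divisor and builds on known methods. Differentiation at a very general point comes from \cite{ekl} and \cite{nakamaye}. Hwang and Keum \cite{hk} showed that small Seshadri constants produce fibrations. Proposition \ref{minkowski}(1) is due to \cite{ai}, and degree estimates related to Proposition \ref{minkowski}(3) appear in \cite{ballay}. We include proofs of the forms we need. The use of a slope filtration to govern successive minima is modeled on \cite{fw}, and the use of Siu's inequality in Proposition \ref{height} is familiar from height inequalities such as that of \cite{dgh}. On surfaces, Theorem \ref{seshadri} can also be deduced from \cite{el}.
\end{rmk}

\section{Background}

Varieties are irreducible, reduced and projective over $\mathbb{C}$. The statements above are unaffected by passing to a resolution. We therefore assume that $X$ is smooth and that $A$ is a nef and big Cartier divisor. We write $D_t=A+tL$ for rational $t\ge1$. A \emph{fiber} of a rational map means the closure of a fiber on its domain of definition.

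\subsection{Generic points}

Fix a countable algebraically closed field $k\subset\mathbb{C}$ over which the varieties and divisors under discussion are defined. A complex point is \emph{generic} if it lies on no proper subvariety defined over $k$. A subvariety is \emph{covering} if it contains a generic point. A very general point of a covering subvariety is again generic.

The group $\Aut(\mathbb{C}/k)$ acts transitively on the generic points and preserves dimensions, multiplicities and intersection numbers. Thus the polygon and the successive minima can be computed at any generic point, and they do not change when $k$ is enlarged.

A big $\mathbb{Q}$-divisor defined over $k$ has an effective representative defined over $k$, which misses every generic point. Hence big and pseudo-effective $\mathbb{Q}$-divisors defined over $k$ remain so on covering subvarieties.

\subsection{Numerical dimension}

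For $L$ nef and $\dim V=d$, the number $\nu(V)=\nu(L|_V)$ is the largest $j$ with $L^j\cdot H^{d-j}\cdot V>0$, where $H$ is ample. Products of nef classes are monotone for the pseudo-effective order. So $H$ may be replaced by any nef divisor that is big on $V$, and the numerical dimension of nef divisors is monotone for the same order. Since $A$ and $L$ are Cartier, every covering subvariety satisfies
\begin{equation}\label{integrality}
t^{\nu(V)}\le D_t^d\cdot V\le t^{\nu(V)}\,(A+L)^d\cdot V .
\end{equation}
It will be essential that the lower bound has no constant depending on $V$.

We use three standard results, all found in \cite{laz}. Let $M$ and $N$ be nef $\mathbb{Q}$-divisors on a variety of dimension $r$.
\begin{itemize}
\item (Siu) If $M^r>rM^{r-1}\cdot N$, then $M-N$ is big.
\item (Khovanskii--Teissier) If $r=d+w$ with $w\ge1$, and $a_j=M^{d+j}\cdot N^{w-j}$, then $a_0^{w-1}a_w\le a_1^w$.
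\item (\cite{bdpp}) A divisor with non-negative degree on every curve through a generic point is pseudo-effective.
\end{itemize}

\subsection{Degrees}

Let $D$ be a big $\mathbb{Q}$-divisor. For sufficiently divisible $m$, let $X_m\to X$ resolve the base ideal of $|mD|$, and let $M_m$ be the moving part. For a covering subvariety $V$ of dimension $d$ with strict transform $V_m$, put
\[
\deg_D(V)=\sup_m\frac{M_m^d\cdot V_m}{m^d}.
\]
The terms do not decrease when $m$ is replaced by a multiple. Since $V\not\subset\bB_+(D)$, the number $\deg_D(V)$ equals the restricted volume $\vol_{X|V}(D)$, and it equals $D^d\cdot V$ when $D$ is nef \cite{elmnp}. In particular $\deg_D(X)=\vol(D)$.

\begin{lem}\label{bezout}
Let $M$ be a nef Cartier divisor on a smooth variety, and let $V\subset W$ be subvarieties, with $V$ of codimension $c$ in $W$. For $1\le j\le c$, let $\mathcal{S}_j\subset|M|$ be a linear system whose members have multiplicity at least $e_j>0$ along $V$. Suppose that the base locus of $\mathcal{S}_j$ contains no subvariety of codimension $j-1$ in $W$ that contains $V$. Then
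\[
M^{\dim W}\cdot W\ge e_1\cdots e_c\;M^{\dim V}\cdot V.
\]
\end{lem}

\begin{proof}
Put $W_0=W$. A general $G_j\in\mathcal{S}_j$ meets the cycle $W_{j-1}$ properly. Let $W_j$ be the part of $G_j\cdot W_{j-1}$ whose components contain $V$. At each step the $M$-degree does not increase, and the multiplicity along $V$ is multiplied by at least $e_j$. The last cycle is a multiple of $V$.
\end{proof}

\section{Successive Minima}\label{minimasection}

In this section $D$ is a big $\mathbb{Q}$-divisor and $x$ is a generic point.

\begin{defn}\label{minimadefn}
For $s>0$, let $\bB_x(s)$ be the common zero locus of all sections $\sigma\in H^0(X,mD)$ with $\ord_x\sigma>ms$, as $m$ runs over the positive integers with $mD$ integral. Set
\[
\lambda_i=\lambda_i(D)=\inf\{s \mid \dim_x\bB_x(s)\ge i\}.
\]
\end{defn}

These are the minima of \cite{ai}, listed in increasing order. They are positive because $D$ is big. If $H$ is very ample, then $\lambda_n\le D\cdot H^{n-1}$. The sets $\bB_x(s)$ increase with $s$, and $\bB_x(s)=\bigcap_{s'>s}\bB_x(s')$. By the Noetherian property the infimum is therefore attained.

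\subsection{Differentiation}

\begin{lem}\label{differentiation}
Let $y\in\bB_x(s)$ be a generic point of $X$.
\begin{enumerate}
\item Every non-zero $\sigma\in H^0(X,mD)$ satisfies $\ord_y\sigma\ge\ord_x\sigma-ms$.
\item $\bB_y(s')\subset\bB_x(s+s')$ for every $s'>0$.
\end{enumerate}
\end{lem}

\begin{proof}
A derivation $\partial$ of $\mathbb{C}$ over $k$ acts on $H^0(X,mD)=H^0(X_k,mD)\otimes_k\mathbb{C}$ through the second factor. In a local trivialization defined over $k$, it acts as a derivation of the ring of functions. It therefore lowers the order of vanishing at any point by at most one.

Choose a transcendence basis $z_1,\dots,z_n$ of $k(X)$. Since $y$ is generic, the functions $u_j=z_j-z_j(y)$ are local coordinates at $y$, and the numbers $z_j(y)$ are algebraically independent over $k$. Choose derivations $\partial_i$ with $\partial_i(z_j(y))=\delta_{ij}$. Then $\partial_iu_j=-\delta_{ij}$, so $\partial_i$ acts on leading forms at $y$ as $-\partial/\partial u_i$. Thus, if a non-zero section vanishes at $y$, some $\partial_i$ lowers its order there by exactly one.

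Repeating this $\ord_y\sigma$ times gives a section $\sigma'$ with $\sigma'(y)\ne0$ and $\ord_x\sigma'\ge\ord_x\sigma-\ord_y\sigma$. Since $y\in\bB_x(s)$, we have $\ord_x\sigma'\le ms$. This proves (1). By (1), a section of order greater than $m(s+s')$ at $x$ has order greater than $ms'$ at $y$, which gives (2).
\end{proof}

\subsection{Minima and degrees}

\begin{prop}\label{minkowski}
Let $V\ni x$ be a subvariety of dimension $d\ge1$.
\begin{enumerate}
\item $\vol(D)\le n!\,\lambda_1\cdots\lambda_n$ and $\vol(D)\le\lambda_n^n$.
\item If $V\not\subset\bB_x(s)$, then $\deg_D(V)\ge\lambda_1\cdots\lambda_{d-1}\,s$. In particular $\deg_D(V)\ge\lambda_1\cdots\lambda_d$.
\item Suppose that $V\subset\bB_x(s)$. For $d<i\le n$, let $s_i>s$ be such that every component of $\bB_x(s_i)$ containing $V$ has dimension less than $i$. Then
\[
\deg_D(V)\prod_{i>d}(s_i-s)\le\vol(D).
\]
\end{enumerate}
\end{prop}

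\begin{proof}
(1) For each $i$ choose an $i$-dimensional subvariety $V_i\subset\bB_x(\lambda_i)$ through $x$, and let $C_i\subset\mathbb{P}^{n-1}$ be its projectivized tangent cone. Choose general coordinates $u_1,\dots,u_n$ at $x$, and put $\Lambda_l=\{u_1=\dots=u_l=0\}\subset\mathbb{P}^{n-1}$. Then $C_i\cap\Lambda_l$ has pure dimension $i-1-l$ for $l<i$, and it is empty for $l=i$.

Let $\sigma\in H^0(X,mD)$ have order $j$ at $x$ and leading form $\phi_0$. By Lemma \ref{differentiation}, $\sigma$ has multiplicity at least $j-m\lambda_i$ along $V_i$. Blowing up $x$ and restricting to the exceptional divisor, we see that $\phi_0$ has at least this multiplicity along $C_i$.

Inductively, let $u_l^{a_l}$ be the largest power of $u_l$ dividing $\phi_{l-1}$, and put $\phi_l=(\phi_{l-1}/u_l^{a_l})|_{\Lambda_l}$. For $l\le i$, no component of $C_i\cap\Lambda_{l-1}$ lies in $\Lambda_l$, so division by $u_l^{a_l}$ does not change the multiplicity along it. Restriction does not lower multiplicities. Hence the non-zero form $\phi_{i-1}/u_i^{a_i}$ has multiplicity at least $j-m\lambda_i$ at some point. Its degree is $j-a_1-\dots-a_i$, so
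\[
a_1+\dots+a_i\le m\lambda_i .
\]
The vector $(a_1,\dots,a_n)$ is the initial exponent of $\sigma$ for a monomial order, so it takes exactly $h^0(X,mD)$ values. Counting the possible values gives both bounds.

For (2) and (3), fix finitely many numbers $s'$. For all sufficiently divisible $m$, the sections of $mD$ of order greater than $ms'$ at $x$ have common zero locus $\bB_x(s')$. They define linear subsystems $\mathcal{S}(s')\subset|M_m|$, and $X_m\to X$ is an isomorphism near $x$.

(2) Choose $0<s_i'<\lambda_i$ for $i<d$. Apply Lemma \ref{bezout} to $\{x\}\subset V_m$, using $\mathcal{S}(s),\mathcal{S}(s'_{d-1}),\dots,\mathcal{S}(s'_1)$ in this order. Then let $s_i'$ tend to $\lambda_i$. The last assertion follows since any $s<\lambda_d$ is allowed.

(3) By Lemma \ref{differentiation}, the members of $\mathcal{S}(s_i)$ have multiplicity at least $m(s_i-s)$ along $V_m$. Apply Lemma \ref{bezout} to $V_m\subset X_m$, using $\mathcal{S}(s_n),\dots,\mathcal{S}(s_{d+1})$, and take the supremum over $m$.
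\end{proof}

\subsection{Gaps and fibrations}

\begin{prop}\label{gap}
Suppose that $0<d<n$ and $\lambda_{d+1}>2\lambda_d$. For $\lambda_d\le s<\lambda_{d+1}-\lambda_d$, the set $\bB_x(s)$ has a single component $F_x$ through $x$. It is independent of $s$, has dimension $d$, and satisfies
\[
\deg_D(F_x)\le2^nn!\,\lambda_1\cdots\lambda_d .
\]
There is a dominant rational map defined over $k$ whose fiber through each generic point $x$ is $F_x$.
\end{prop}

\begin{proof}
Let $V$ be a $d$-dimensional component of $\bB_x(\lambda_d)$ through $x$, and let $y$ be a very general point of $V$. For rational $s<\lambda_{d+1}-\lambda_d$, the set $\bB_x(\lambda_d+s)$ has dimension $d$ at $x$. Thus $V$ is one of its components, and it is the only one through $y$. By Lemma \ref{differentiation}(2), every component of $\bB_y(s)$ through $y$ lies in $V$. On the other hand $\dim_y\bB_y(\lambda_d)=d$.

So the first assertions hold at $y$, with $F_y=V$. By conjugation they hold at every generic point, and $F_x=V$. The degree bound follows from parts (1) and (3) of Proposition \ref{minkowski}, with $s=\lambda_d$ and $s_i$ increasing to $\lambda_i$.

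The assignment $x\mapsto F_x$ commutes with $\Aut(\mathbb{C}/k)$. Hence the Hilbert point of $F_x$ is defined over $k(x)$, and $x\mapsto[F_x]$ comes from a rational map $\pi$ defined over $k$. We have seen that $\pi$ is constant on $F_x$. Conversely, a generic point $y$ with $\pi(y)=\pi(x)$ lies in $F_y=F_x$, and such points are dense in the fiber over $\pi(x)$.
\end{proof}

\section{The $\mu$-reduction Maps}

In this section and the next, $L$ is nef. The sets $\bB_x(s)$ and the minima $\lambda_i$ refer to $D_t$.

\subsection{Construction}

\begin{proof}[Proof of Theorem \ref{growth}:]
Put $p_0=1$ and $p_d=\lambda_1\cdots\lambda_d$. It suffices to show that $\log p_d=P(d)\log t+O(1)$.

Each vertex of $P$ has the form $(d,\nu(V))$ for a fixed $V\ni x$ of dimension $d$. Proposition \ref{minkowski}(2) and \eqref{integrality} give $p_d=O(t^{P(d)})$ at the vertices. The function $d\mapsto\log p_d$ is convex and $P$ is affine between vertices, so this upper bound holds for all $d$.

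For the lower bound, fix $t$. Call $d$ a break if $d\in\{0,n\}$ or $\lambda_{d+1}>2\lambda_d$. At a break $d>0$, Proposition \ref{gap} or Proposition \ref{minkowski}(1) provides a $d$-dimensional $V\ni x$, possibly depending on $t$, with
\[
t^{P(d)}\le t^{\nu(V)}\le D_t^d\cdot V\le2^nn!\,p_d .
\]
Between consecutive breaks, the minima differ by a factor of at most $2^n$. There $\log p_d$ is affine in $d$ up to an error depending only on $n$. Since $P$ is convex, the lower bound at the breaks extends to all $d$.
\end{proof}

Since $\lambda_n=O(t)$, all slopes are at most $1$. In particular, if $V$ passes through a very general point of a variety $W$, then
\begin{equation}\label{easyaddition}
\nu(W)\le\nu(V)+\dim W-\dim V .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, parts (1) and (2):]
Let $d$ be the number of slopes that are at most $\mu$. Then $(d,P(d))$ is a vertex, and $d$ is the largest minimizer of $P(i)-\mu i$.

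If $0<d<n$, then $\lambda_{d+1}/\lambda_d\to\infty$ by Theorem \ref{growth}. For large $t$, let $F(t)\ni x$ be the fiber given by Proposition \ref{gap}. Put $F(t)=\{x\}$ if $d=0$, and $F(t)=X$ if $d=n$. When $d<n$ we have $t^\mu=o(\lambda_{d+1})$, so in all cases:
\begin{itemize}
\item[$(*)$] Given $C$, for all large $t$ every subvariety through $x$ contained in $\bB_x(Ct^\mu)$ lies in $F(t)$.
\end{itemize}

Let $V\ni x$ be a minimizer of $\nu(V)-\mu\dim V$ of dimension $j>0$. Then $j\le d$ and $\nu(V)=P(j)$, so $D_t^j\cdot V=O(\lambda_1\cdots\lambda_j)$. Proposition \ref{minkowski}(2) gives $V\subset\bB_x(C\lambda_j)$ for some constant $C$. By $(*)$, $V\subset F(t)$ for large $t$.

The vertex $(d,P(d))$ is realized by a minimizer of dimension $d$, and this minimizer must equal $F(t)$. So $F=F(t)$ is independent of $t\gg0$ and satisfies (1). Let $\pi_\mu$ be the corresponding rational map. By (1) it depends only on $\mu$ and the numerical class of $L$.

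Now let $V\ni x$ have dimension $j>0$ and all slopes at most $\mu$. Let $y$ be very general in $V$. By Theorem \ref{growth} on a resolution of $V$, we have $\lambda_j(D_t|_V)\le Ct^\mu$. Any section of $mD_t$ with order greater than $mCt^\mu$ at $y$ therefore vanishes on $V$. Thus $V\subset\bB_y(Ct^\mu)$, and by $(*)$, $V$ lies in the fiber of $\pi_\mu$ through $y$. As $\pi_\mu$ is defined at $x\in V$, this fiber is $F$.

Finally, $(*)$ shows that the fibers increase with $\mu$. Hence each vertex of $P$ over $[0,d]$ is realized by a subvariety of $F$ through a very general point of $F$. Every subvariety through such a point is covering in $X$. So the polygon of $L|_F$ is the restriction of $P$ to $[0,d]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chains}:]
By (2), $\pi_\mu$ is constant on the very general members of the families, so it is constant. Thus all $n$ slopes are at most $\mu$.
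\end{proof}

\subsection{Descent}

Let $B$ be a smooth variety and let $U\subset B\times X$ be a subvariety dominating $X$, both defined over $k$. Suppose that $g:U\to B$ is flat and that its fiber $V$ over a generic point is a variety of dimension $d>0$. Put $e=\nu(V)$, pull $L$ and $A$ back to $U$, and define
\[
N=g_*(L^{e+1}\cdot A^{d-e}).
\]
The degree of this divisor class on a curve $C\subset B$ is $L^{e+1}\cdot A^{d-e}\cdot g^{-1}(C)$. In particular $N$ is nef.

\begin{prop}\label{height}
Suppose that all slopes of $L|_V$ are less than $1$. There is a rational $\epsilon>0$ such that
\[
L\cdot\Sigma\ge\epsilon\,g^*N\cdot\Sigma
\]
for every curve $\Sigma$ through a generic point of $U$. In particular $L-\epsilon g^*N$ is pseudo-effective.
\end{prop}

\begin{proof}
Put $K=(A+L)^d\cdot V$ and fix a rational $\epsilon$ with $0<\epsilon<1/((d+1)K)$. Put $\ell=g^*N\cdot\Sigma$; we may assume $\ell>0$.

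Pull the family back to the normalization of $\Sigma$. Let $Y$ be a resolution of the resulting variety that is an isomorphism over its smooth locus. Since $g$ is smooth at generic points of $U$, the tautological section lifts to a section $S\subset Y$. Let $G$ be the class of a fiber. For $0<s\le1$ we have
\[
(L+sA)^{d+1}\cdot Y\ge s^{d-e}\ell,\qquad (L+sA)^d\cdot G\le s^{d-e}K .
\]
By Siu's inequality $L+sA-\epsilon\ell G$ is big for rational $s$ in this range. Hence $M=L-\epsilon\ell G$ is pseudo-effective on $Y$. We must show that $M\cdot S\ge0$.

Suppose that $M\cdot S<0$. Fix an ample $H$ on $Y$. For each positive integer $t$, choose an effective $\mathbb{Q}$-divisor $\Gamma_t\sim_{\mathbb{Q}}H+tM$.

The conormal bundle $\mathcal{N}^\vee$ of $S$ has a filtration whose quotients are line bundles, say of degrees at most $c$ with $c>0$. An effective integral divisor $\Gamma$ of multiplicity $j$ along $S$ defines a non-zero section of $\mathrm{Sym}^j\mathcal{N}^\vee\otimes\mathcal{O}_S(\Gamma)$. Hence $jc+\Gamma\cdot S\ge0$. It follows that $\mult_S\Gamma_t\ge c't$ for some $c'>0$ and all large $t$.

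Choose a very general fiber $G'$ of $Y$, contained in no $\Gamma_t$. The point $S\cap G'$ maps to a generic point $(b,y)$ of $U$. So $y$ is a generic point of $U_b$ over the algebraic closure of $k(b)$, and $G'\to U_b$ is a resolution that is an isomorphism near $y$.

As $A|_{G'}$ is big, $(aA-H)|_{G'}$ is $\mathbb{Q}$-linearly equivalent to an effective divisor for some integer $a>0$. Adding that divisor to $\Gamma_t|_{G'}$ gives an effective representative of $(aA+tL)|_{G'}$ with multiplicity at least $c't$ at $y$. Sections of line bundles pulled back from $U_b$ are the same on all its resolutions. We may therefore pass to a resolution defined over the algebraic closure of $k(b)$, and we find
\[
\lambda_d\big((aA+tL)|_{U_b}\big)\ge c't .
\]
But $U_b$ is conjugate to $V$, so its slopes are less than $1$. This contradicts Theorem \ref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (3) and (4):]
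Put $d=\dim F$ and $e=\nu(F)$. If $d=0$ take $L_Z=L$, and if $d=n$ take $L_Z=0$. Otherwise let $Z$ be a resolution of the image of $\pi_\mu$ in the Hilbert scheme, and let $g:U\to Z$ be the universal family. The map $U\to X$ is birational. By (2) and Proposition \ref{height}, the nef class $L_Z=\epsilon N$ makes $L-g^*L_Z$ pseudo-effective.

Let $W\subset Z$ be covering, of dimension $w>0$. Put $f=\nu(L_Z|_W)$ and fix an ample $H$ on $Z$. By flatness $U_W=g^{-1}(W)$ is a covering subvariety of $U$. So $L-g^*L_Z$ is pseudo-effective on $U_W$, and $L$ and $L+g^*L_Z$ have the same numerical dimension there. Since
\[
L^e\cdot A^{d-e}\cdot g^*(L_Z^f\cdot H^{w-f})\cdot U_W>0,
\]
we get $\nu(U_W)\ge e+f$.

For the opposite inequality put $H_t=H+tL_Z$ and
\[
a_j=D_t^{d+j}\cdot g^*H_t^{w-j}\cdot U_W .
\]
For $j\ge e+2$, the nef class $g_*(L^j\cdot A^{d+1-j})$ has degree zero on a very general complete intersection curve, by \eqref{easyaddition}. It is therefore numerically trivial. Expanding $D_t^{d+1}$, we see that $Ct^eH_t-g_*(D_t^{d+1})$ is nef for some constant $C$. Thus
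\[
a_1\le Ct^e\,(H_t^w\cdot W)\le C\,(D_t^d\cdot F)(H_t^w\cdot W)=Ca_0 .
\]
The Khovanskii--Teissier inequality gives $a_w\le C^wa_0=O(t^{e+f})$. Hence $\nu(U_W)\le e+f$.

The formula for $\nu(U_W)$ shows that the polygon of $L_Z$ lies on or above $w\mapsto P(d+w)-P(d)$. The vertices of this function are realized by the images of the fibers of $\pi_{\mu'}$ for $\mu'\ge\mu$. This completes (3).

By (1), the fiber of $\pi_0$ is the largest subvariety through $x$ on which $L$ is numerically trivial. So $\pi_0$ is the nef reduction map. If no slope lies in the interval $(\mu,1)$, then all slopes of $L_Z$ equal $1$, so $L_Z$ is big.

Finally, suppose that $L$ dominates $h:X\dashrightarrow\mathbb{P}^N$. We may assume that $h$ is a morphism defined over $k$, and that $d>0$. For some rational $\delta>0$, the divisor $D_t-\delta t\,h^*\mathcal{O}(1)$ is big for all $t$. A multiple $m$ of it has a section $\tau$ with $\tau(x)\neq0$. If $u$ is a linear form vanishing at $h(x)$, then $\tau\cdot(h^*u)^{m\delta t}$ has order at least $m\delta t$ at $x$. For large $t$ this section vanishes on $F\subset\bB_x(\lambda_d)$, because $\lambda_d=o(t)$. So $h^*u$ vanishes on $F$ for every such $u$, and $h$ contracts $F$.
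\end{proof}

\begin{proof}[Proof of Corollary \ref{width}:]
If $\mu_n=1$, the base in (4) has positive dimension and $L_Z$ is big, so $L$ dominates a non-constant map. Otherwise $\mu_n=a/b$ for integers with $a\le\nu$ and $a<b$. Then $\mu_n\le\nu/(\nu+1)$, and Theorem \ref{growth} applies.
\end{proof}

\subsection{Examples}

\begin{exmple}\label{quadrics}
Let $X$ be the blow-up of $\mathbb{P}^3$ at eight very general points, and let $L=-\frac12K_X$ be the class of the quadrics through them. Then $L$ is nef, $\nu(L)=2$, and only countably many curves are $L$-trivial \cite{lo}. A quadric $Q$ of the pencil has $\nu(Q)=1$. The slopes are therefore $\frac12,\frac12,1$. The nef reduction map is the identity and $\pi_{1/2}$ is the pencil. As the pencil has a base curve, the $\mu$-reduction maps need not be almost proper.
\end{exmple}

\begin{exmple}\label{allpolygons}
Let $a,b\ge1$. Take a simple abelian variety $Y$ of dimension $b$ and $\mathbb{Z}$-linearly independent $N_1,\dots,N_a\in\mathrm{Pic}^0(Y)$. On $X=\mathbb{P}(\mathcal{O}\oplus N_1\oplus\dots\oplus N_a)$ the class $L=\mathcal{O}(1)$ is nef, with $\nu(L)=a$. The extension $G$ of $Y$ by $\mathbb{G}_m^a$ defined by the $N_i$ acts on $X$ with a dense free orbit, and it fixes the class of $L$.

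By Theorem \ref{main}(1), translation carries the fiber of $\pi_{\mu_1}$ through one generic point to the fiber through any other. So the fibers are closures of cosets of a connected subgroup $G'\ne0$. Since $L$ is relatively ample over $Y$ and $\mu_1<1$, the group $G'$ is not contained in $\mathbb{G}_m^a$. It therefore surjects onto $Y$, and $G/G'$ is a torus. The independence of the $N_i$ means that $G$ has no non-trivial characters. Thus $G'=G$, and all slopes equal $a/(a+b)$.

Now consider $L_1\boxtimes L_2$ on $X_1\times X_2$. If a covering subvariety $V$ has image $V_1$ in $X_1$ and very general fiber $V_2$, then $\nu(V)\ge\nu(V_1)+\nu(V_2)$, with equality for products. So the slopes of a product are those of its factors taken together. Using trivial and ample factors as well, we realize every convex polygon that starts at the origin and has integral vertices and slopes in $[0,1]$.
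\end{exmple}

\section{Seshadri Constants}

In this section we assume $0<\mu_1<1$ and write $\mu=\mu_1$. The key to Theorem \ref{seshadri} is that subvarieties of minimal slope cannot move while passing through a generic point.

\begin{lem}\label{rigidity}
Let $V$ be a subvariety of dimension $d>0$ through a generic point $x$, with $\nu(V)=\mu d$. Then $V$ is defined over a countable algebraically closed extension of $k$ over which $x$ is a generic point of $V$. In particular $V$ is smooth at $x$.
\end{lem}

\begin{proof}
Every covering subvariety $W$ satisfies $\nu(W)\ge\mu\dim W$, so all slopes of $L|_V$ equal $\mu$. Let $B$ be a resolution of the Zariski closure over $k$ of the Hilbert point of $V$. Let $g:U\to B$ be the universal family, and let $b\in B$ be the generic point corresponding to $V$.

Suppose that $\dim B>n-d$. Through a generic point of $U$ there is then a curve $\Sigma$ contracted by $U\to X$. Proposition \ref{height} gives $g^*N\cdot\Sigma=0$. The members of the family parametrized by $g(\Sigma)$ sweep out a covering subvariety $W$ of dimension $d+1$. The definition of $N$ shows that $\nu(W)\le\mu d<\mu(d+1)$, a contradiction.

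So $k(b)$ has transcendence degree at most $n-d$ over $k$. As $k(x)$ has transcendence degree $n$, the point $x\in V$ has transcendence degree $d$ over $k(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seshadri}:]
Let $c$ denote the right-hand side. The minimum exists because each term is a root, of order at most $n$, of a positive integer. We have $\varepsilon(D_t)^d\le D_t^d\cdot V$ for every $V\ni x$ of dimension $d$. Hence the upper limit is at most $c$.

Fix $\eta>0$. For each $t$ choose a curve $C\ni x$ such that
\[
r=\frac{D_t\cdot C}{\mult_xC}\le(1+\eta)\,\varepsilon(D_t).
\]
A section of $mD_t$ of order greater than $mr$ at $x$ vanishes on $C$, so $C\subset\bB_x(r)$ and $r\ge\lambda_1$. Thus $r/t^\mu$ is bounded above and below by positive constants. By $(*)$, for large $t$ the curve $C$ lies in the fiber $F$ of $\pi_\mu$.

Starting from $F$, we construct a decreasing chain of subvarieties $V\supset C$ with
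\begin{equation}\label{smalldegree}
D_t^{\dim V}\cdot V=O(t^{\mu\dim V}).
\end{equation}
The subvarieties may depend on $t$, but the implied constants will not.

Suppose that $V$ has been constructed, and put $d=\dim V$. Since $\mu$ is rational, \eqref{integrality} and \eqref{smalldegree} force $\nu(V)=\mu d$ once $t$ is large. By Lemma \ref{rigidity}, Section \ref{minimasection} applies at the point $x$ to $D_t$ on a resolution $V'$ of $V$. Write $\bB'(s)$ for the resulting subsets of $V'$. The strict transform of $C$ lies in $\bB'(r)$.

Put $s_l=(1+l\eta)r$ for $0\le l\le n$. Choose components $W_l$ of $\bB'(s_l)$ that contain the strict transform of $C$ and satisfy $W_0\subset\dots\subset W_n$. Their dimensions lie between $1$ and $n$, so $W_l=W_{l+1}$ for some $l<n$. Call this variety $W$.

If $W\ne V'$, then Proposition \ref{minkowski}(3) gives
\[
D_t^{\dim W}\cdot W\le\frac{D_t^d\cdot V}{(\eta r)^{d-\dim W}} .
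\]
The image of $W$ in $X$ then satisfies \eqref{smalldegree}, and we take it as the next member of the chain.

After fewer than $n$ steps we reach the case $W=V'$. Then $\lambda_d(D_t|_{V'})\le s_l$, and Proposition \ref{minkowski}(1) yields
\[
(ct^\mu)^d\le D_t^d\cdot V\le s_l^d\le\big((1+n\eta)(1+\eta)\,\varepsilon(D_t)\big)^d .
\]
The first inequality holds because $\nu(V)=\mu d$ and all terms in the expansion of $D_t^d\cdot V$ are non-negative. Letting $\eta\to0$ finishes the proof.
\end{proof}

\begin{exmple}
If $\nu(L)=1$ and $n(L)=n\ge2$, then $\mu=1/n$, and only $V=X$ occurs in the minimum. Hence
\[
\varepsilon(A+tL)\sim(n\,t\,L\cdot A^{n-1})^{1/n}.
\]
In Example \ref{quadrics} only the quadric through $x$ occurs, and $\varepsilon(A+tL)\sim(2t\,L^2\cdot A)^{1/2}$.
\end{exmple}

\section{Pseudo-effective Divisors}

We recall the universal properties in Theorems 1.1 and 1.2 of \cite{lehmann}. Let $f$ be a fibration on a smooth model of $X$.
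\begin{itemize}
\item If $f$ contracts every $L$-trivial curve through a very general point, then $f$ factors through the $L$-trivial reduction map.
\item If the positive part $P_\sigma(L)$ on that model is numerically trivial on a general fiber of $f$, then the pseudo-effective reduction map factors through $f$.
\end{itemize}

\begin{thrm}\label{psef}
Let $L$ be a pseudo-effective $\mathbb{Q}$-divisor.
\begin{enumerate}
\item If $\lambda_{d+1}(D_t)/\lambda_d(D_t)\to\infty$, then the fibration of Proposition \ref{gap} is independent of $t\gg0$ and of $A$. It depends only on the numerical class of $L$. As $d$ varies, these fibrations form a tower.
\item Among the subvarieties $V$ through a very general point for which $\vol_{X|V}(D_t)$ stays bounded, there is one containing all the others. It is the fiber of a rational map $\beta$. The map $\beta$ factors through the $L$-trivial reduction map, and the pseudo-effective reduction map factors through $\beta$.
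\end{enumerate}
\end{thrm}

\begin{proof}
Suppose that $D$ is big and $D'-D$ is pseudo-effective. For rational $\delta>0$, a multiple of $(1+\delta)D'-D$ has a section vanishing at no generic point. Multiplying by its powers and letting $\delta\to0$, we see that every generic point of $\bB_x(s)$ for $D'$ lies in $\bB_x(s)$ for $D$. The same then holds for the components through $x$, and $\lambda_i(D)\le\lambda_i(D')$.

Consequently, suppose that $bD-D'$ and $bD'-D$ are both pseudo-effective. If $\lambda_{d+1}(D)/\lambda_d(D)$ is large in terms of $b$, then Proposition \ref{gap} gives the same fibers for $D$ and $D'$. We apply this to $D_t$ and $D_{t'}$ for $t\le t'\le2t$, and to $A+tL$ and $A'+tL'$ for $L'\equiv L$. The fibers are nested because the sets $\bB_x(s)$ are. This proves (1).

For (2), let $d$ be the number of minima that stay bounded. The minima are non-decreasing in $t$, so (1) gives a map $\beta$ with $d$-dimensional fiber $F$. We take the identity if $d=0$ and the constant map if $d=n$. The degree $\deg_{D_t}(F)$ is bounded, by Proposition \ref{gap} or Proposition \ref{minkowski}(1).

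Conversely, suppose that $V\ni x$ has bounded degree. By Proposition \ref{minkowski}(2), $V$ lies in $\bB_x(C)$ for some constant $C$, hence in $F$. This applies to every $L$-trivial curve through $x$, which gives the first factorization.

For the second we may assume that $d>0$. By (1) we may also pass to a smooth model on which $\beta$ is a morphism, and take $A$ ample there. The moving part of $|mD_t|$, added to $|mA|$, gives a subsystem of $|m(D_t+A)|$. Passing to the limit in $m$,
\[
d\,P_\sigma(D_t)\cdot A^{d-1}\cdot F\le\deg_{D_t+A}(F)=2^d\deg_{D_{t/2}}(F)=O(1).
\]
Since $P_\sigma(D_t)/t\to P_\sigma(L)$, the pseudo-effective class $P_\sigma(L)|_F$ has degree zero. It is therefore numerically trivial on $F$, and so on a general fiber.
\end{proof}

\end{document}
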